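\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\R}{\mathbb R}
\newcommand{\om}{\Omega}
\newcommand{\pom}{\partial\Omega}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\cM}{\mathcal M}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[The $p$-Laplacian in Lipschitz domains]{Localization and sharp $W^{1,q}$ estimates for the $p$-Laplacian in Lipschitz domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

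\begin{abstract}
We determine the exponents $q>p$ for which the Calder\'on--Zygmund estimate for the $p$-Laplacian holds in every bounded Lipschitz domain of $\R^n$. The condition is $q\le p+1$ if $p\le n-1$, and $q\le np/(n-1)$ if $p\ge n-1$. It is the same for equations and for systems, and for Dirichlet and Neumann conditions. We also find the sharp range when the measure is weighted by a power of the distance to the boundary. This extends the $W^{1,q}$ theorems of Jerison--Kenig and Fabes--Mendez--Mitrea, above the energy exponent, from $p=2$ to all $1<p<\infty$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper settles the question of how integrable the gradient of a solution to the $p$-Laplace system must be in a Lipschitz domain. Let $n\ge2$, $N\ge1$ and $1<p<\infty$. Let $\om\subset\R^n$ be a bounded Lipschitz domain, and let $u:\om\to\R^N$ be the energy solution of
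\begin{equation}\label{pde}
\divg(|Du|^{p-2}Du)=\divg(|F|^{p-2}F)\qquad\text{in }\om,
\end{equation}
with the homogeneous Dirichlet or Neumann condition. The estimate in question is
\begin{equation}\label{CZ}
\|Du\|_{L^q(\om)}\le C\|F\|_{L^q(\om)}.
\end{equation}
For $q=p$ it is the energy inequality. We show that for $q>p$ it holds in every bounded Lipschitz domain if and only if
\begin{equation}\label{range}
q\le p+\frac1\kappa,\qquad\text{where}\qquad \kappa:=\min\Big\{1,\frac{n-1}p\Big\}.
\end{equation}

For $p=2$, condition \eqref{range} reads $q\le3$ if $n\ge3$ and $q\le4$ if $n=2$. This case is the theorem of Jerison and Kenig \cite{JK} for the Dirichlet problem, which was preceded by Dahlberg's estimates for Green potentials \cite{Da}, and of Fabes, Mendez and Mitrea \cite{FMM} for the Neumann problem. Shen \cite{Sh} and Geng \cite{Ge} later deduced such linear estimates from local bounds for solutions with vanishing boundary data.

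For $p\ne2$, the interior version of \eqref{CZ} holds for all $p\le q<\infty$ by the work of Iwaniec \cite{Iw} and of DiBenedetto and Manfredi \cite{DM}. Up to the boundary, a prescribed exponent $q$ has been reached when the boundary is smooth, or flat to a degree that depends on $q$; see \cite{KZ,BWZ,MP,BBDL}. Bounds for $\|Du\|_\infty$ are known in convex domains \cite{CM} and in domains with H\"older continuous normal \cite{GWZ}. In a general Lipschitz domain the picture was incomplete. Self-improvement gives \eqref{CZ} for $q$ slightly above $p$, by an amount that depends on the domain \cite{KK}. For $p\ge2$ and regular data, Savar\'e \cite{Sa} proved that $u\in W^{1+s,p}$ for all $s<1/p$, and hence $Du\in L^q$ for $q<np/(n-1)$. That gain disappears as $n\to\infty$, whereas the gain in \eqref{range} is always at least one. To our knowledge the sharp range was not known for $p\neq2$, even when $N=1$.

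Our first result is a localization estimate. It is stated above the graph of a Lipschitz function $\vp$. We write $t(x)=x_n-\vp(x')$ for the height and $T(y,r)=\{|x'-y|<r,\ 0<t(x)<r\}$ for the Carleson boxes. A \emph{null solution} is a $p$-harmonic map in such a box with zero Dirichlet data or zero Neumann data on the graph (Definition~\ref{def.null}).

\begin{theorem}\label{thm.loc}
Let $\vp:\R^{n-1}\to\R$ be $L$-Lipschitz. There is $\ve=\ve(n,N,p,L)>0$ with the following property. If $\beta>-1$ and $p\le q<p+\frac{1+\beta}\kappa+\ve$, then every null solution $u$ in $T(y,10r)$ satisfies
\[
\Big(\frac1{r^{n+\beta}}\int_{T(y,r)}|Du|^q\,t^\beta\,dx\Big)^{1/q}\le C\Big(\fint_{T(y,10r)}|Du|^p\,dx\Big)^{1/p},
\]
where $C=C(n,N,p,L,q,\beta)$.
\end{theorem}

\begin{remark}
We comment on the proof. A domain variation, as in \cite{Sa}, shows that a boundary layer of thickness $h$ carries energy $O(h)$. Together with a pointwise bound, this handles $q<p+(1+\beta)/\kappa$. To reach and pass the endpoint we need a reverse H\"older inequality along the layers. For $p=2$ such inequalities come from the $L^2$ theory of the boundary value problems \cite{DK}. For positive $p$-harmonic functions vanishing on the boundary they were proved by Lewis and Nystr\"om \cite{LN}, and their result offers another route to the scalar Dirichlet case. Here we use neither linearity nor positivity. Instead we show by compactness that if $Du$ is small on one layer, then $u$ is close to a map that is $p$-harmonic across the boundary and constant on the other side. Interior regularity then forces the energy density to decay (Lemma~\ref{lem.decay}).
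\end{remark}

The second result is the global estimate. We put $\delta(x)=\dist(x,\pom)$ and allow nonzero Dirichlet data $g$.

\begin{theorem}\label{thm.global}
Let $\om\subset\R^n$ be a bounded Lipschitz domain with constant $L$, and let $\ve$ be as in Theorem~\ref{thm.loc}. Suppose that
\[
-1<\beta<\frac qp-1,\qquad p<q<p+\frac{1+\beta}\kappa+\ve .
\]
Let $u$ solve \eqref{pde} with Dirichlet data $g$, or with the Neumann condition, in which case we set $g=0$. Then
\[
\int_\om|Du|^q\delta^\beta\,dx\le C\int_\om\big(|F|^q+|Dg|^q\big)\delta^\beta\,dx,
\]
where $C=C(N,p,q,\beta,\om)$.
\end{theorem}

The third result shows that no larger range is valid for all Lipschitz domains.

\begin{theorem}\label{thm.sharp}
Suppose that $-1<\beta<\frac qp-1$ and $q>p+\frac{1+\beta}\kappa$. For each of the two boundary conditions there are a bounded Lipschitz domain $\om\subset\R^n$ and $F\in C(\overline\om;\R^n)$ such that the scalar solution of \eqref{pde}, with $g=0$, satisfies
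\[
\int_\om|\nabla u|^q\delta^\beta\,dx=\infty .
\]
\end{theorem}

Adding zero components gives examples for every $N$, so the case $\beta=0$ of the last two theorems is the criterion \eqref{range}. For $p\ge n-1$ the examples have a single singular point. When $p>n-1$ they are governed by the homogeneity $1-(n-1)/p$ of the positive $p$-harmonic function in the complement of a ray, which was identified by Akman, Lewis and Vogel \cite{ALV}. For $p<n-1$ our examples are singular on a Cantor set of dimension $n-1-p$.

The restriction $\beta<q/p-1$ guarantees that the data have finite energy; we do not consider solutions below the energy class. The weighted estimate corresponds to boundary data in the Besov space $B^s_{q,q}(\pom)$ with $s=1-(1+\beta)/q$. For $p=2$ and $n\ge3$ the borderline is $s=2/q$, as in \cite{JK}.

\section{Definitions}

We write $\xi:\zeta$ and $|\xi|$ for the Euclidean inner product and norm on $\R^{N\times n}$, and $S(\xi)=|\xi|^{p-2}\xi$. A map $u\in W^{1,p}_{\rm loc}$ is $p$-harmonic if $\Delta_pu:=\divg S(Du)=0$ weakly. For every $\eta>0$ there is $C_\eta$ such that
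\begin{equation}\label{mono}
|\xi-\zeta|^p\le\eta|\xi|^p+C_\eta\,(S(\xi)-S(\zeta)):(\xi-\zeta).
\end{equation}
Indeed, by homogeneity it suffices to consider the compact set on which $|\xi|+|\zeta|=1$ and $|\xi-\zeta|^p\ge\eta|\xi|^p$. There $\xi\ne\zeta$, so the last product is positive.

\subsection{Lipschitz domains and Carleson boxes}

Let $\vp:\R^{n-1}\to\R$ be $L$-Lipschitz and let $t(x)=x_n-\vp(x')$. With $\Delta(y,r)$ the open ball in $\R^{n-1}$, we set
\begin{align*}
Z(y,r)&=\{x:\ x'\in\Delta(y,r),\ |t(x)|<r\},\\
T(y,r)&=Z(y,r)\cap\{t>0\},\qquad T^h(y,r)=T(y,r)\cap\{t<h\}.
\end{align*}
The map $x\mapsto(x',t(x))$ is bi-Lipschitz and preserves volume. Hence the Sobolev and Poincar\'e inequalities hold on $T(y,r)$, with constants that depend on $\vp$ only through $L$.

A bounded domain $\om$ is Lipschitz with constant $L$ if there is $r_0>0$ such that for each $z\in\pom$, in suitable orthonormal coordinates, $\om\cap B(z,r_0)=\{t>0\}\cap B(z,r_0)$ for some $L$-Lipschitz $\vp$.

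\subsection{Solutions}

\begin{definition}
Let $F\in L^p(\om;\R^{N\times n})$ and $g\in W^{1,p}(\om;\R^N)$. A map $u\in g+W^{1,p}_0(\om;\R^N)$ solves \eqref{pde} with Dirichlet data $g$ if
\[
\int_\om S(Du):D\psi=\int_\om S(F):D\psi
\]
for all $\psi\in W_0^{1,p}(\om;\R^N)$. A map $u\in W^{1,p}(\om;\R^N)$ solves \eqref{pde} with the Neumann condition if this identity holds for all $\psi\in W^{1,p}(\om;\R^N)$.
\end{definition}

Solutions exist by minimization, and $Du$ is unique. Testing with $u-g$ gives
\begin{equation}\label{energy}
\int_\om|Du|^p\le C\int_\om(|F|^p+|Dg|^p).
\end{equation}

\begin{definition}\label{def.null}
Let $T=T(y,r)$ and $Z=Z(y,r)$. In the Neumann case, a map $\psi\in W^{1,p}(T;\R^N)$ is \emph{admissible} if it vanishes outside a compact subset of $Z$. In the Dirichlet case we require in addition that its extension by zero belong to $W^{1,p}(Z;\R^N)$. A map $u\in W^{1,p}(T;\R^N)$ is a \emph{null solution} in $T$ if
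\[
\int_TS(Du):D\psi=0\qquad\text{for all admissible }\psi
\]
and, in the Dirichlet case, its extension by zero belongs to $W^{1,p}(Z;\R^N)$.
\end{definition}

In the Dirichlet case admissible maps lie in $W_0^{1,p}(T;\R^N)$, as one sees by translating them upwards. A null solution in a box is a null solution in every box that it contains. For such boxes we write
\[
G(y,r)=\Big(\fint_{T(y,r)}|Du|^p\Big)^{1/p}.
\]

\subsection{Weights}

Let $\om$ be a bounded Lipschitz domain, and regard $\delta$ as a function on $\R^n$. For every ball of radius $r$ and every $h\le r$, the part of the ball where $\delta<h$ has measure at most $Chr^{n-1}$. Consequently
\begin{equation}\label{wavg}
\fint_{B(x,r)}\delta^b\approx(r+\delta(x))^b\qquad\text{for every }b>-1.
\end{equation}
Thus $w=\delta^\beta$ belongs to the Muckenhoupt class $A_s(\R^n)$ if $s>1$ and $-1<\beta<s-1$. We use three standard consequences \cite[Chapter V]{St}. The measure $w\,dx$ is doubling. The Hardy--Littlewood maximal operator is bounded on $L^s(w)$. Finally, there is $\tau>0$ such that $w(Y)\le C(|Y|/|Q|)^\tau w(Q)$ for all cubes $Q$ and measurable sets $Y\subset Q$.

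\section{Basic estimates}

In this section and the next, constants depend only on $n,N,p,L$ unless stated otherwise. We first record two known results. The interior estimate is due to Uhlenbeck \cite{Uh} for $p\ge2$; see \cite{AF} for $p<2$.

\begin{lemma}[Interior regularity]\label{lem.int}
There is $\alpha>0$ such that every $p$-harmonic map $v$ in a ball $B_r$ satisfies
\[
\sup_{B_{r/2}}|Dv|+r^\alpha[Dv]_{C^\alpha(B_{r/2})}\le C\Big(\fint_{B_r}|Dv|^p\Big)^{1/p}.
\]
\end{lemma}

\begin{lemma}[Gehring's lemma, see {\cite[Chapter 6]{Gi}}]\label{lem.geh}
Let $0\le\Psi\in L^p(\Delta(0,2))$ satisfy $(\fint_\Delta\Psi^p)^{1/p}\le C_0\fint_\Delta\Psi$ for all balls $\Delta\subset\Delta(0,2)$. Then
\[
\|\Psi\|_{L^{p+\ve}(\Delta(0,1))}\le C\|\Psi\|_{L^p(\Delta(0,2))},
\]
where $\ve>0$ and $C$ depend only on $n,p,C_0$.
\end{lemma}

The next estimate replaces the Rellich identity. Its proof is a version of the translation method of \cite{Sa}.

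\begin{lemma}[Energy of a layer]\label{lem.layer}
If $u$ is a null solution in $T(y,2r)$ and $0<h\le r$, then
\[
\int_{T^h(y,r)}|Du|^p\le C\,\frac hr\int_{T(y,2r)}|Du|^p.
\]
\end{lemma}

\begin{proof}
We may assume that $r=1$ and that $h$ is small. Write $T=T(y,2)$, $Z=Z(y,2)$ and $T^h=T^h(y,1)$. Take a Lipschitz function $0\le\chi\le1$ with compact support in $Z$, equal to $1$ on $Z(y,1)$, and with $|\nabla\chi|\le C$. The maps
\[
\Phi_\pm(x)=x\pm h\chi(x)e_n
\]
are bi-Lipschitz homeomorphisms of $Z$ with $|D\Phi_\pm-I|\le Ch$. Put $\tilde u=u\circ\Phi_+$ in the Neumann case. In the Dirichlet case extend $u$ by zero and put $\tilde u=u\circ\Phi_-$. In both cases $\tilde u-u$ is admissible, so
\begin{equation}\label{breg}
\int_T\big(|D\tilde u|^p-|Du|^p\big)=\int_T\big(|D\tilde u|^p-|Du|^p-pS(Du):(D\tilde u-Du)\big).
\end{equation}
The integrand on the right is nonnegative by convexity.

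In the Neumann case $\Phi_+(T)\subset T\setminus T^h$. Hence \eqref{breg} and a change of variables give
\[
\int_T|Du|^p\le\int_T|D\tilde u|^p\le(1+Ch)\int_{T\setminus T^h}|Du|^p,
\]
which implies the claim.

In the Dirichlet case the left side of \eqref{breg} is at most $Ch\int_T|Du|^p$. On $T^h$ we have $\tilde u=0$, so there the integrand on the right equals $(p-1)|Du|^p$.
\end{proof}

\begin{lemma}[Growth of the energy density]\label{lem.growth}
If $u$ is a null solution in $T(y,r)$ and $0<h\le r$, then $G(y,h)\le C(r/h)^\kappa G(y,r)$.
\end{lemma}

\begin{proof}
We may assume that $r=1$ and $h\le1/4$. Since $T(y,h)\subset T^h(y,1/2)$, Lemma~\ref{lem.layer} gives $G(y,h)^p\le Ch^{1-n}G(y,1)^p$. It remains to show that $G(y,h)\le Ch^{-1}G(y,1)$.

In the Neumann case we subtract from $u$ its mean over $T(y,1)$. In both cases Poincar\'e's inequality then gives $\|u\|_{L^p(T(y,1))}\le CG(y,1)$. Let $b\ge0$ and $m_k=\min\{|u|,k\}$, and let $\chi\ge0$ be Lipschitz with compact support in $Z(y,1)$. The map $\chi^pm_k^bu$ is admissible, and $Du:D(m_k^bu)\ge m_k^b|Du|^2$. Testing with it and using H\"older's inequality, we get
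\begin{equation}\label{cacc}
\int\chi^pm_k^b|Du|^p\le p^p\int m_k^b|u|^p|\nabla\chi|^p.
\end{equation}
We now run Moser's iteration. Fix $\sigma>1$ with $W^{1,p}\subset L^{\sigma p}$ on $T(y,1)$. Apply this embedding to $\chi|u|m_k^{b/p}$, use \eqref{cacc}, and let $k\to\infty$. For $\ell=p+b$ and $\frac12\le\rho'<\rho\le1$ this yields
\[
\|u\|_{L^{\sigma\ell}(T(y,\rho'))}\le\Big(\frac{C\ell}{\rho-\rho'}\Big)^{p/\ell}\|u\|_{L^\ell(T(y,\rho))}.
\]
Iterating with $\ell=\sigma^jp$ gives $|u|\le CG(y,1)$ on $T(y,1/2)$. To finish, use \eqref{cacc} with $b=0$ and a cutoff between $Z(y,h)$ and $Z(y,2h)$.
\end{proof}

\section{Proof of Theorem~\ref{thm.loc}}

Lemma~\ref{lem.layer} bounds the gradient on a layer by its average over a box. The main step is the following partial converse, in which the layer enters only through an $L^1$ average.

\begin{lemma}\label{lem.decay}
There are $\theta\in(0,1/2)$ and $C$ such that, for every null solution $u$ in $T(y,r)$ and every $0<h\le r/2$,
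\[
G(y,\theta r)\le\frac12G(y,r)+C\fint_{T^h(y,r)}|Du|.
\]
\end{lemma}

\begin{proof}
We normalize so that $y=0$, $\vp(0)=0$, $r=1$ and $G(0,1)=1$. Let $\rho=1/(4+4L)$ and $B=B(0,\rho)$, so that $B\subset Z(0,1/2)$. Consider $\theta$ with $(2+L)\theta\le\rho/2$, and suppose that no constant $C$ works for this $\theta$. We show that this is impossible when $\theta$ is small.

We always have $G(0,\theta)\le\theta^{-n/p}$. So there are $L$-Lipschitz functions $\vp_j$, normalized null solutions $u_j$, and numbers $h_j\le1/2$ such that, with the obvious notation,
\begin{equation}\label{contra}
G_j(0,\theta)>\frac12,\qquad a_j:=\frac1{h_j}\int_{T_j^{h_j}(0,1)}|Du_j|\to0.
\end{equation}
We may assume that $\vp_j\to\vp$ locally uniformly. Define $\xi_j$ on $B$ to be $Du_j$ where $t_j>0$ and zero elsewhere. By Lemma~\ref{lem.int}, a subsequence converges locally uniformly on $B\cap\{t\ne0\}$ to a field $\xi$, and $\xi=0$ where $t<0$. By Lemma~\ref{lem.layer}, for small $s>0$,
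\[
\limsup_{j\to\infty}\int_{B\cap\{|t|<s\}}|\xi_j|^p\le Cs.
\]
Away from the graph the $\xi_j$ are uniformly bounded on $B$, again by Lemma~\ref{lem.int}. Hence $\xi_j\to\xi$ in $L^p(B)$, and $\|\xi\|_{L^p(B)}\le C$.

We claim that $\xi$ is the gradient of a $p$-harmonic map in the whole ball $B$. Let $\psi\in C_c^\infty(B;\R^N)$ and put $\chi_j=(1-t_j/h_j)_+$ on $T_j=T_j(0,1)$. The map $(1-\chi_j)\psi$ lies in $W_0^{1,s}(T_j;\R^N)$ for every finite $s$. Since $u_j$ is $p$-harmonic in $T_j$,
\[
\Big|\int_BS(\xi_j):D\psi\Big|=\Big|\int_{T_j}S(Du_j):D(\chi_j\psi)\Big|\le\frac{C_\psi}{h_j}\int_{T_j^{h_j}(0,1/2)}|Du_j|^{p-1}.
\]
The measures $h_j^{-1}dx$ on $T_j^{h_j}(0,1/2)$ have bounded mass. With respect to them, $Du_j$ is bounded in $L^p$ by Lemma~\ref{lem.layer}, and tends to zero in $L^1$ by \eqref{contra}. By H\"older's inequality the right side above tends to zero. Thus $\divg S(\xi)=0$ in $B$. In the same way, since $Du_j$ is curl free in $T_j$, for $1\le k,l\le n$ we have
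\begin{multline*}
\Big|\int_B(\xi_je_k\cdot\partial_l\psi-\xi_je_l\cdot\partial_k\psi)\Big|\\
=\Big|\int_{T_j}\big(\partial_ku_j\cdot\partial_l(\chi_j\psi)-\partial_lu_j\cdot\partial_k(\chi_j\psi)\big)\Big|\le C_\psi a_j\to0.
\end{multline*}
So $\xi=Dv$ for some $v\in W^{1,p}(B;\R^N)$, and the claim follows.

By Lemma~\ref{lem.int}, $Dv$ is H\"older continuous on $B(0,\rho/2)$, with a bound that depends only on $n,N,p,L$. It vanishes below the graph, and hence at the origin. Therefore $|Dv(x)|\le C|x|^\alpha$ on $B(0,\rho/2)$. Since $T_j(0,\theta)\subset B(0,(2+L)\theta)$, we obtain
\[
\frac12\le\limsup_{j\to\infty}G_j(0,\theta)\le C\theta^\alpha,
\]
with $C$ independent of $\theta$. This is false for small $\theta$.
\end{proof}

\begin{lemma}\label{lem.slice}
There are $\ve>0$ and $C$ such that every null solution in $T(0,10)$ with $G(0,10)=1$ satisfies
\[
\int_{\Delta(0,1)}G(y,h)^{p+\ve}\,dy\le C\qquad\text{for all }0<h\le1/2.
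\]
\end{lemma}

\begin{proof}
Fix $h$. Let $f(y)=G(y,h)$ for $|y|<4$ and $f(y)=0$ otherwise. In this proof $\cM$ is the centered maximal operator on $\R^{n-1}$. If $\rho\ge h$ and $\Delta(y,2\rho)\subset\Delta(0,4)$, then Fubini's theorem and H\"older's inequality give
\begin{equation}\label{fub}
\int_{\Delta(y,\rho)}f^p\le\frac1h\int_{T^h(y,2\rho)}|Du|^p,\qquad
\frac1h\int_{T^h(y,\rho)}|Du|\le\int_{\Delta(y,2\rho)}f.
\end{equation}
Likewise $\int f^p\le h^{-1}\int_{T^h(0,5)}|Du|^p\le C$, by Lemma~\ref{lem.layer}.

Let $|y|<2$. By Lemma~\ref{lem.decay} and the second inequality in \eqref{fub},
\[
G(y,\theta\rho)\le\tfrac12G(y,\rho)+C\cM f(y)\qquad\text{for }2h\le\rho\le1.
\]
We iterate this, starting from $G(y,1)\le C$, and compare each radius with the next larger power of $\theta$. Since also $G(y,\rho)\le C$ for $1\le\rho\le4$, we get
\begin{equation}\label{allscales}
G(y,\rho)\le C(1+\cM f(y))\qquad\text{for }2h\le\rho\le4.
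\end{equation}

We next bound the averages of $f^p$ over the balls $\Delta(y,\rho)$. If $h\le\rho\le1$, the average is at most $CG(y,4\rho)^p$, by the first inequality in \eqref{fub} and Lemma~\ref{lem.layer}. If $\rho<h$, then $f\le CG(y,2h)$ on the ball. If $\rho>1$, the average is at most $C$. With $\Psi=1+\cM f$, these bounds and \eqref{allscales} show that
\begin{equation}\label{MfM}
\cM(f^p)\le C\Psi^p\qquad\text{on }\Delta(0,2).
\end{equation}

Now let $\Delta\subset\Delta(0,2)$ be a ball and let $y\in\Delta$. On $\Delta$ we have $\cM f\le\cM(f\one_{3\Delta})+C\cM f(y)$. The maximal theorem and \eqref{MfM} give
\[
\fint_\Delta\Psi^p\le C\Psi(y)^p+C\fint_{3\Delta}f^p\le C\Psi(y)^p+C\cM(f^p)(y)\le C\Psi(y)^p.
\]
Taking $p$-th roots and averaging over $y\in\Delta$, we see that $\Psi$ satisfies the hypothesis of Lemma~\ref{lem.geh}, with a constant independent of $h$. Since $f\le\Psi$ almost everywhere and $\|\Psi\|_{L^p(\Delta(0,2))}\le C$, the lemma follows.
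\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.loc}]
We may assume that $y=0$, $r=1$ and $G(0,10)=1$. Let $\ve$ be as in Lemma~\ref{lem.slice}. By Lemma~\ref{lem.int}, $|Du|\le C$ on $T(0,1)\cap\{t>1/4\}$. The rest of $T(0,1)$ is the union of the sets
\[
R_h=T(0,1)\cap\{h/4<t\le h/2\},\qquad h=2^{-k},\quad k\ge1.
\]
If $x\in R_h$, then $B(x,h/(8+8L))\subset T(x',h)$, and so $|Du(x)|\le CG(x',h)$. By Lemma~\ref{lem.growth}, $G(\cdot,h)\le Ch^{-\kappa}$ on $\Delta(0,1)$. Hence Lemma~\ref{lem.slice} yields
\[
\int_{R_h}|Du|^qt^\beta\le Ch^{1+\beta}\int_{\Delta(0,1)}G(y,h)^q\,dy\le Ch^{1+\beta-\kappa(q-p-\ve)_+}.
\]
The last exponent is positive by our assumptions on $q$ and $\beta$, so we can sum over $k$.
\end{proof}

\section{Proof of Theorem~\ref{thm.global}}

We pass from the local to the global estimate by the real variable method of Caffarelli and Peral \cite{CP}; compare \cite{Sh}, and \cite{MP} for weights. Constants may now depend on $\om$, $q$ and $\beta$. Fix $q_1$ with
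\[
q<q_1<p+\frac{1+\beta}\kappa+\ve .
\]
Put $s=q/p$, $s_1=q_1/p$ and $w=\delta^\beta$, so that $w\in A_s\subset A_{s_1}$. We extend $Du$ and $H:=|F|+|Dg|$ by zero to $\R^n$.

\begin{lemma}\label{lem.comp}
There are $K\ge2$ and $r_1>0$ such that for each ball $B\subset\R^n$ of radius $r\le r_1$ there is a field $\xi_B$ on $B$ with
\begin{equation}\label{comp1}
\Big(\frac1{w(B)}\int_B|\xi_B|^{q_1}w\Big)^{p/q_1}\le C\fint_{KB}(|Du|^p+H^p)
\end{equation}
and, for every $\eta>0$,
\begin{equation}\label{comp2}
\fint_B|Du-\xi_B|^p\le\eta\fint_{KB}|Du|^p+C_\eta\fint_{KB}H^p.
\end{equation}
\end{lemma}

\begin{proof}
If $B\cap\om=\emptyset$, take $\xi_B=0$. If $2B\subset\om$, let $D_B=2B$ and $X=W^{1,p}_0(D_B;\R^N)$. In the remaining case $2B$ contains a point $z\in\pom$. We then use the graph coordinates at $z$ and put $\rho=3(1+L)r$ and $D_B=T(z',10\rho)$. If $r_1$ is small and $K$ is large, then
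\[
B\cap\om\subset T(z',\rho),\qquad D_B=\om\cap Z(z',10\rho)\subset KB,
\]
and $\delta\approx t$ on $D_B$. In this case let $X$ be the closure of the admissible maps in $W^{1,p}(D_B;\R^N)$.

In both cases the elements of $X$, extended by zero, are test functions for \eqref{pde}. Let $v$ minimize $\int_{D_B}|Dv|^p$ over $u-g+X$, and set $\xi_B=Dv\,\one_\om$ on $B$. Then
\begin{equation}\label{vbound}
\int_{D_B}|Dv|^p\le C\int_{D_B}(|Du|^p+H^p).
\end{equation}
In the interior case, \eqref{comp1} follows from \eqref{vbound} and Lemma~\ref{lem.int}. In the boundary case $v$ is a null solution in $D_B$, and $w(B)\approx r^{n+\beta}$ by \eqref{wavg}. So \eqref{comp1} follows from \eqref{vbound} and Theorem~\ref{thm.loc}.

To prove \eqref{comp2}, test the equations for $u$ and $v$ with $u-g-v\in X$. This gives
\begin{multline*}
\int_{D_B}(S(Du)-S(Dv)):(Du-Dv)\\
=\int_{D_B}S(F):(Du-Dg-Dv)+\int_{D_B}(S(Du)-S(Dv)):Dg.
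\end{multline*}
By Young's inequality and \eqref{vbound}, for every $\eta'>0$ the right side is at most $\eta'\int_{D_B}|Du|^p+C_{\eta'}\int_{D_B}H^p$. Now apply \eqref{mono} with a small parameter, and then take $\eta'$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.global}]
We may assume that $Du\not\equiv0$ and $\int H^qw<\infty$. Let $\cM$ now be the uncentered maximal operator over balls in $\R^n$, and put
\[
O_\lambda=\{\cM(|Du|^p)>\lambda\},\qquad V=\cM(H^p),\qquad\lambda_0=C_0\int_\om|Du|^p.
\]
The open set $O_{\lambda_0}$ lies in a fixed bounded neighbourhood of $\om$, and its measure is at most $C/C_0$. We fix $C_0$ so large that every cube contained in it has diameter at most $r_1/3$.

We claim that there are $\Lambda>1$ and $\gamma\in(0,1)$ such that
\begin{equation}\label{good}
w(O_{\Lambda\lambda})\le\tfrac12\Lambda^{-s}w(O_\lambda)+w(\{V>\gamma\lambda\})\qquad\text{for all }\lambda\ge\lambda_0.
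\end{equation}
Let $Q$ be a Whitney cube of $O_\lambda$ that contains a point where $V\le\gamma\lambda$. Let $B$ be the concentric ball of radius $3\diam Q$. A fixed multiple of $B$ meets the complement of $O_\lambda$. So the average of $|Du|^p$ is at most $C\lambda$ over every ball that meets $Q$ and has radius at least $\diam Q$. In particular
\[
\fint_{KB}|Du|^p\le C\lambda,\qquad\text{and also}\qquad\fint_{KB}H^p\le\gamma\lambda.
\]
Smaller balls that meet $Q$ are contained in $B$. Hence, for large $\Lambda$, the set $Q\cap O_{\Lambda\lambda}$ is contained in $Y_1\cup Y_2$, where
\begin{align*}
Y_1&=Q\cap\{\cM(|\xi_B|^p\one_B)>2^{-p}\Lambda\lambda\},\\
Y_2&=Q\cap\{\cM(|Du-\xi_B|^p\one_B)>2^{-p}\Lambda\lambda\}.
\end{align*}
By \eqref{comp1} and the boundedness of $\cM$ on $L^{s_1}(w)$, we have $w(Y_1)\le C\Lambda^{-s_1}w(Q)$. By \eqref{comp2} and the weak $(1,1)$ inequality, $|Y_2|\le C(\eta+C_\eta\gamma)|Q|$. Therefore
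\[
w(Q\cap O_{\Lambda\lambda})\le C\big(\Lambda^{-s_1}+(\eta+C_\eta\gamma)^\tau\big)w(Q).
\]
Since $s_1>s$, we can choose $\Lambda$, then $\eta$, then $\gamma$, so that the right side is at most $\frac12\Lambda^{-s}w(Q)$. All other Whitney cubes lie in $\{V>\gamma\lambda\}$. Summing over the cubes proves \eqref{good}.

Multiply \eqref{good} by $\lambda^{s-1}$ and integrate over $(\lambda_0,R)$. Because $w(O_{\lambda_0})\le C$, the first term on the right is finite and can be absorbed. Letting $R\to\infty$, we get
\[
\int_{\lambda_0}^\infty\lambda^{s-1}w(O_\lambda)\,d\lambda\le C\lambda_0^s+C\int V^sw\le C\lambda_0^s+C\int H^qw.
\]
It follows that $\int_\om|Du|^qw\le C\lambda_0^s+C\int H^qw$. Finally, \eqref{energy}, H\"older's inequality and $\beta<s-1$ give $\lambda_0^s\le C(\int H^p)^s\le C\int H^qw$.
\end{proof}

\section{Proof of Theorem~\ref{thm.sharp}}

In this section $N=1$. We write $x=(x',x_n)$ and $x'=(x_1,x'')$, and we put $d=(n-1-p)_+$. Note that
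\begin{equation}\label{codim}
n-d=1+\kappa p.
\end{equation}
If $d=0$, let $E=\{0\}\subset\R^{n-1}$. If $d>0$, then $d<n-2$, and we let $E=\{0\}\times\mathcal C^{n-2}$, where $\mathcal C\subset[0,1]$ is the symmetric Cantor set of dimension $d/(n-2)$. The set $E$ is Ahlfors $d$-regular. In particular, for $0<\rho,r\le1$ and $z\in E$, the set $E\cap\overline{\Delta(z,3r)}$ can be covered by $C\rho^{-d}$ balls of radius $\rho r$, and $E$ contains a $\rho$-separated set of at least $c\rho^{-d}$ points. For $M\ge10$ let
\[
K_M=\{x:\ x_n\le-M\dist(x',E)\}.
\]
This is a thin Lipschitz thickening of the slit $E\times(-\infty,0]$. We will show that positive solutions outside $K_M$ decay slowly at the tips $E\times\{0\}$.

To treat both boundary conditions at once, we consider the equations
\begin{equation}\label{aeq}
\divg\big((a\nabla v\cdot\nabla v)^{\frac{p-2}2}a\nabla v\big)=0,
\end{equation}
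where $a$ is a measurable symmetric matrix with $\|a-I\|\le1/2$. We use the following classical facts from \cite[Chapters 2, 3, 6 and 7]{HKM}. Positive solutions of \eqref{aeq} satisfy the interior Harnack, H\"older and Caccioppoli estimates with constants depending only on $n$ and $p$. Nonnegative supersolutions satisfy the weak Harnack inequality, and the comparison principle holds. If $p<n$, a compact set of finite $(n-p)$-dimensional Hausdorff measure has zero $p$-capacity, and it is removable for bounded supersolutions.

For $p>n-1$ we need a barrier. The homogeneity of the function $U$ below is the one found in \cite{ALV}; we include a direct construction.

\begin{lemma}\label{lem.barrier}
Let $p>n-1$ and $\lambda>1-\kappa$, and let $\vt\in[0,\pi]$ be the angle between $x$ and $e_n$. There is a continuous function $W$ on $\R^n$, homogeneous of degree $\lambda$, such that $\{W>0\}$ is a cone $\{\vt<\vt_0\}$ with $0<\vt_0<\pi$. In this cone $W$ is smooth and $\Delta_pW\ge0$.
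\end{lemma}

\begin{proof}
Let $\mu=1-\kappa=(p+1-n)/p$. For $0\le\vt<\pi$ put
\[
m(\vt)=\frac{2\sin\vt}{p\cos\vt+R(\vt)},\qquad R(\vt)=\sqrt{(p-2)^2\cos^2\vt+4(p-1)}.
\]
Since $R^2=p^2\cos^2\vt+4(p-1)\sin^2\vt$, we have $2(p-1)\,m\sin\vt=R-p\cos\vt$. It follows that
\begin{equation}\label{quad}
(p-1)m^2\sin\vt+pm\cos\vt-\sin\vt=0,\qquad\cos\vt+m\sin\vt>0.
\end{equation}
Let $\phi(\vt)=\exp(-\mu\int_0^\vt m)$ and $U=|x|^\mu\phi(\vt)$. The function $\phi$ is decreasing, and it is a smooth function of $\cos\vt\in(-1,1]$. So $U$ is smooth off the closed negative $x_n$-axis, and
\[
\nabla U=\mu|x|^{\mu-1}\phi\,(e_r-m\,e_\vt),\qquad e_n=\cos\vt\,e_r-\sin\vt\,e_\vt.
\]
Consider the field
\[
X=|\nabla U|^pe_n-p|\nabla U|^{p-2}\partial_nU\,\nabla U,\qquad\divg X=-p\,\partial_nU\,\Delta_pU.
\]
The equation in \eqref{quad} says that $X\cdot e_\vt=0$. Thus $X$ points in the radial direction. It is homogeneous of degree $p(\mu-1)=1-n$, and so $\divg X=0$. The inequality in \eqref{quad} says that $\partial_nU>0$. Hence $\Delta_pU=0$.

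Let $k=\lambda/\mu>1$. Then $\Delta_p(U^k)>0$ where $\vt<\pi$. We take
\[
W=U^k-\tau|x|^\lambda=|x|^\lambda\psi(\vt),\qquad\psi=\phi^k-\tau,
\]
with $\tau>0$ small. On the unit sphere, where $\psi>0$, the quantity $|\nabla W|^{2-p}\Delta_pW$ equals
\begin{equation}\label{polar}
\psi''+(n-2)\cot\vt\,\psi'+(p-2)\frac{\psi'^2(\psi''+\lambda^2\psi)}{\lambda^2\psi^2+\psi'^2}+c_1\psi,
\end{equation}
with $c_1=\lambda(\lambda+n-2)+(p-2)\lambda(\lambda-1)$. Put $s=\pi-\vt$. The function $s\,m$ is smooth up to $s=0$, where it equals $p/(p-1)$. So $\phi$ is $s^\gamma$ times a smooth positive function of $s$, with $\gamma=(p+1-n)/(p-1)$. The derivatives of $\psi$ do not depend on $\tau$, and $0<\psi\le\phi^k$. Therefore, as $s\to0$ and uniformly in $\tau$, the expression \eqref{polar} equals
\[
\frac{k\gamma\phi^k}{s^2}\big[(p-1)(k\gamma-1)+n-2+O(s)\big]=\frac{k\gamma\phi^k}{s^2}\big[(k-1)(p+1-n)+O(s)\big].
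\]
This is positive for $s<s_0$, with $s_0$ independent of $\tau$. Near the compact part $\{s\ge s_0\}$ of the sphere, $W\to U^k$ in $C^2$ as $\tau\to0$. So $\Delta_pW>0$ there as well when $\tau$ is small.
\end{proof}

\begin{lemma}\label{lem.slow}
Let $\lambda>1-\kappa$. There are $\theta\in(0,1/2)$ and $M\ge10$ with the following property. Let $z\in E$ and $0<r\le1$, and let $v$ be a positive solution of \eqref{aeq} in $B((z,0),2r)\setminus K_M$, where $\|a-I\|\le5/M$. Then
\[
v(z,\theta r)\ge\theta^\lambda v(z,r).
\]
\end{lemma}

\begin{proof}
We first treat the limiting situation. Let $E'$ be a Hausdorff limit of sets of the form $r^{-1}(E-z)\cap\overline{\Delta(0,3)}$ with $z\in E$ and $r\le1$, and let $\Sigma=E'\times[-3,0]$. By the covering property of $E$, the set $\Sigma$ has finite $(d+1)$-dimensional Hausdorff measure. The open set $B(0,2)\setminus\Sigma$ is connected, since each of its points can be joined vertically to the upper half ball. Fix $\lambda'\in(1-\kappa,\lambda)$. We claim that every positive $p$-harmonic function $v$ in $B(0,2)\setminus\Sigma$ with $v(e_n)=1$ satisfies
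\begin{equation}\label{limitlower}
v(\theta e_n)\ge c\,\theta^{\lambda'}\qquad\text{for }0<\theta<1,
\end{equation}
with $c=c(n,p,\lambda')>0$.

Suppose that $p\le n-1$, so that $d+1=n-p$ and $\lambda'>0$. Then $\min\{v,1\}$ extends to a supersolution in $B(0,2)$. By Harnack's inequality $v\ge c$ on $B(e_n,1/4)$. The weak Harnack inequality then gives $v\ge c$ on $B(0,1)\setminus\Sigma$, and \eqref{limitlower} follows.

Suppose that $p>n-1$, so that $E'=\{0\}$. Let $W$ be given by Lemma~\ref{lem.barrier} with degree $\lambda'$. By Harnack's inequality $v\ge cW$ on the part of the unit sphere where $\vt\le\vt_0$. Comparison in $\{W>0\}\cap B(0,1)$ gives \eqref{limitlower}.

Now fix $\theta<1/2$ so small that $c\,\theta^{\lambda'}\ge2\theta^\lambda$. Suppose that the lemma fails for this $\theta$ and a sequence $M_j\to\infty$, with data $z_j,r_j,a_j,v_j$. We translate $(z_j,0)$ to the origin, dilate by $1/r_j$, and normalize, so that
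\[
v_j(e_n)=1,\qquad v_j(\theta e_n)<\theta^\lambda.
\]
After passing to a subsequence, the sets $r_j^{-1}(E-z_j)\cap\overline{\Delta(0,3)}$ converge to some $E'$. A point $x\in B(0,2)$ of the rescaled set $K_{M_j}$ has $x_n\le0$ and $\dist(x',r_j^{-1}(E-z_j))\le2/M_j$. So each compact subset of $B(0,2)\setminus\Sigma$ lies in the domain of $v_j$ for large $j$. By the interior estimates, a subsequence converges locally uniformly and weakly in $W^{1,p}_{\rm loc}$ to a positive function $v$ on $B(0,2)\setminus\Sigma$. Test the equation for $v_j$ with $\chi(v_j-v)$, where $\chi\ge0$ is a cutoff. Since $a_j\to I$ uniformly, we get
\[
\int\chi\,(S(\nabla v_j)-S(\nabla v))\cdot(\nabla v_j-\nabla v)\to0.
\]
By \eqref{mono} the gradients converge in $L^p_{\rm loc}$, and so $v$ is $p$-harmonic. But $v(e_n)=1$ and $v(\theta e_n)\le\theta^\lambda$, which contradicts \eqref{limitlower} and the choice of $\theta$.
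\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.sharp}]
By hypothesis $1+\kappa p+\beta<\kappa q$. In view of \eqref{codim}, we can fix $\lambda>1-\kappa$ such that
\begin{equation}\label{neg}
n-d+\beta+(\lambda-1)q<0.
\end{equation}
Let $\theta$ and $M$ be given by Lemma~\ref{lem.slow}, and let $R_0=\sqrt n+4$. Each of the two domains below is the region between a Lipschitz graph and a hyperplane at positive distance from it, over the ball $|x'|<R_0$. Such a region is a bounded Lipschitz domain. From now on constants may depend on the domain and on the solution.

\smallskip
\emph{The Dirichlet problem.} Let
\[
\om=\{|x'|<R_0,\ -M\dist(x',E)<x_n<4\}.
\]
Take $0\le f\in C_c^\infty(\om\cap\{x_n>3\})$ with $f\not\equiv0$, and define $F$ by
\[
S(F)=-e_1\int_{-\infty}^{x_1}f(\sigma,x'',x_n)\,d\sigma.
\]
The solution satisfies $-\Delta_pu=f$, so it is positive. It is $p$-harmonic in $B((z,0),2)\setminus K_M$ for every $z\in E$. In this case we put $v=u$.

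\smallskip
\emph{The Neumann problem.} Put $b(x'')=\dist((0,x''),E)$ and
\[
\om=\{|x'|<R_0,\ -R_1<x_n<M^2|x_1|-Mb(x'')\},
\]
where $R_1>8$ is so large that the graph stays above the height $4-R_1$. This domain is symmetric in $x_1$, and $E\times\{0\}\subset\pom$. Let $\zeta\not\equiv0$ be a smooth, radially nonincreasing bump function supported in the unit ball centered at $(0,2-R_1)$, and define $F$ by $S(F)=\zeta e_1$. By uniqueness, the solution $u$ with mean zero is odd in $x_1$. On the connected set $\om^+=\om\cap\{x_1>0\}$ we have $-\Delta_pu=-\partial_1\zeta\ge0$. Testing with the negative part of $u\one_{\om^+}$ shows that $u\ge0$ in $\om^+$. Since $u\not\equiv0$, it is positive there.

Away from its bottom and lateral sides, $\om^+$ is given by $x_1>\ell(x'',x_n)$, where
\[
\ell(x'',x_n)=M^{-2}\big(x_n+Mb(x'')\big)_+,\qquad|\nabla\ell|\le2/M.
\]
We flatten this graph and reflect. On the union of the balls $B((z,0),2)$, $z\in E$, define
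\[
v(x)=u\big(|x_1|+\ell(x'',x_n),x'',x_n\big).
\]
The set $\{x_1=0,\ \ell=0\}$, through which the two halves of $\om$ communicate, is contained in $K_M$. Take a test function supported in $B((z,0),2)\setminus K_M$, restrict it to either side of $\{x_1=0\}$, and transplant it to $\om^+$. The result extends by zero to an element of $W^{1,p}(\om)$, which vanishes on the support of $\zeta$. The change of variables preserves volume. It follows that $v$ solves \eqref{aeq} in $B((z,0),2)\setminus K_M$ with
\[
a=J^TJ,\qquad J=I-\sgn(x_1)\,\nabla\ell\otimes e_1.
\]
Here $\|a-I\|\le5/M$. By Harnack's inequality $v$ is positive in this set.

\smallskip
\emph{Conclusion in both cases.} The function $v$ is continuous and positive on the compact set $E\times\{1\}$. Iterating Lemma~\ref{lem.slow} and applying Harnack's inequality, we find that
\[
v\ge c\,r^\lambda\quad\text{on }B((z,r),r/4),\qquad\text{for all }z\in E\text{ and }r=\theta^k,\ k\ge1.
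\]
Hence $u\ge c\,r^\lambda$ on a subset of $\om\cap B((z,0),3r)$ of measure at least $c\,r^n$. For large $k$, this subset lies in the Carleson box $T_z=T(z,C_1r)\subset\om$ of the graph, where $C_1$ is a fixed constant. (In the Neumann case the box lies below the graph.) In the Dirichlet case $u$ vanishes on the graph. In the Neumann case $u$ has mean zero on $T_z$ by symmetry. So Poincar\'e's inequality gives
\[
\fint_{T_z}|\nabla u|^p\ge c\,r^{-p}\fint_{T_z}|u|^p\ge c\,r^{(\lambda-1)p}.
\]
Since $-\beta p/(q-p)>-1$, H\"older's inequality and \eqref{wavg} yield
\[
\int_{T_z}|\nabla u|^q\delta^\beta\ge c\,r^{n+\beta}\Big(\fint_{T_z}|\nabla u|^p\Big)^{q/p}\ge c\,r^{n+\beta+(\lambda-1)q}.
\]
There are at least $c\,r^{-d}$ points $z\in E$ whose boxes $T_z$ are pairwise disjoint. Therefore
\[
\int_\om|\nabla u|^q\delta^\beta\ge c\,r^{n-d+\beta+(\lambda-1)q}.
\]
By \eqref{neg} the right side tends to infinity as $k\to\infty$.
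\end{proof}

\begin{thebibliography}{BBDL}

\bibitem[AF]{AF} E. Acerbi and N. Fusco, \emph{Regularity for minimizers of non-quadratic functionals: the case $1<p<2$}, J. Math. Anal. Appl. 140 (1989), 115--135.

\bibitem[ALV]{ALV} M. Akman, J. Lewis and A. Vogel, \emph{Note on an eigenvalue problem with applications to a Minkowski type regularity problem in $\R^n$}, Calc. Var. Partial Differential Equations 59 (2020).

\bibitem[BBDL]{BBDL} A. Kh. Balci, S.-S. Byun, L. Diening and H.-S. Lee, \emph{Global maximal regularity for equations with degenerate weights}, J. Math. Pures Appl. 177 (2023), 484--530.

\bibitem[BWZ]{BWZ} S.-S. Byun, L. Wang and S. Zhou, \emph{Nonlinear elliptic equations with BMO coefficients in Reifenberg domains}, J. Funct. Anal. 250 (2007), 167--196.

\bibitem[CP]{CP} L. A. Caffarelli and I. Peral, \emph{On $W^{1,p}$ estimates for elliptic equations in divergence form}, Comm. Pure Appl. Math. 51 (1998), 1--21.

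\bibitem[CM]{CM} A. Cianchi and V. Maz'ya, \emph{Global boundedness of the gradient for a class of nonlinear elliptic systems}, Arch. Ration. Mech. Anal. 212 (2014), 129--177.

\bibitem[Da]{Da} B. E. J. Dahlberg, \emph{$L^q$-estimates for Green potentials in Lipschitz domains}, Math. Scand. 44 (1979), 149--170.

\bibitem[DK]{DK} B. E. J. Dahlberg and C. E. Kenig, \emph{Hardy spaces and the Neumann problem in $L^p$ for Laplace's equation in Lipschitz domains}, Ann. of Math. 125 (1987), 437--465.

\bibitem[DM]{DM} E. DiBenedetto and J. Manfredi, \emph{On the higher integrability of the gradient of weak solutions of certain degenerate elliptic systems}, Amer. J. Math. 115 (1993), 1107--1134.

\bibitem[FMM]{FMM} E. Fabes, O. Mendez and M. Mitrea, \emph{Boundary layers on Sobolev--Besov spaces and Poisson's equation for the Laplacian in Lipschitz domains}, J. Funct. Anal. 159 (1998), 323--368.

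\bibitem[Ge]{Ge} J. Geng, \emph{$W^{1,p}$ estimates for elliptic problems with Neumann boundary conditions in Lipschitz domains}, Adv. Math. 229 (2012), 2427--2448.

\bibitem[Gi]{Gi} E. Giusti, \emph{Direct Methods in the Calculus of Variations}, World Scientific, 2003.

\bibitem[GWZ]{GWZ} T. Guan, L. Wang and C. Zhou, \emph{Boundary $C^{1,\alpha}$ regularity of the $p$-Laplace system}, arXiv:2612.23646.

\bibitem[HKM]{HKM} J. Heinonen, T. Kilpel\"ainen and O. Martio, \emph{Nonlinear Potential Theory of Degenerate Elliptic Equations}, Oxford University Press, 1993.

\bibitem[Iw]{Iw} T. Iwaniec, \emph{Projections onto gradient fields and $L^p$-estimates for degenerated elliptic operators}, Studia Math. 75 (1983), 293--312.

\bibitem[JK]{JK} D. Jerison and C. E. Kenig, \emph{The inhomogeneous Dirichlet problem in Lipschitz domains}, J. Funct. Anal. 130 (1995), 161--219.

\bibitem[KK]{KK} T. Kilpel\"ainen and P. Koskela, \emph{Global integrability of the gradients of solutions to partial differential equations}, Nonlinear Anal. 23 (1994), 899--909.

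\bibitem[KZ]{KZ} J. Kinnunen and S. Zhou, \emph{A boundary estimate for nonlinear equations with discontinuous coefficients}, Differential Integral Equations 14 (2001), 475--492.

\bibitem[LN]{LN} J. L. Lewis and K. Nystr\"om, \emph{Boundary behaviour for $p$ harmonic functions in Lipschitz and starlike Lipschitz ring domains}, Ann. Sci. \'Ecole Norm. Sup. 40 (2007), 765--813.

\bibitem[MP]{MP} T. Mengesha and N. C. Phuc, \emph{Global estimates for quasilinear elliptic equations on Reifenberg flat domains}, Arch. Ration. Mech. Anal. 203 (2012), 189--216.

\bibitem[Sa]{Sa} G. Savar\'e, \emph{Regularity results for elliptic equations in Lipschitz domains}, J. Funct. Anal. 152 (1998), 176--201.

\bibitem[Sh]{Sh} Z. Shen, \emph{Bounds of Riesz transforms on $L^p$ spaces for second order elliptic operators}, Ann. Inst. Fourier 55 (2005), 173--197.

\bibitem[St]{St} E. M. Stein, \emph{Harmonic Analysis: Real-Variable Methods, Orthogonality, and Oscillatory Integrals}, Princeton University Press, 1993.

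\bibitem[Uh]{Uh} K. Uhlenbeck, \emph{Regularity for a class of non-linear elliptic systems}, Acta Math. 138 (1977), 219--240.

\end{thebibliography}

\end{document}
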